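\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{On the Moore bound: a polynomial improvement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\nib}[1]{\noindent {\bf #1}}
\newcommand{\eps}{\varepsilon}
\def\qed{\hfill $\Box$}

\begin{document}
\maketitle

\begin{abstract}
The Moore bound $M(d,g)$ is the classical lower bound on the order of a graph with average degree $d$ and girth $g$. For integers $d\ge 3$ it can be attained only when $g\in\{3,4,5,6,8,12\}$, but for the other values of $g$ it has been improved only by small additive constants. We improve it by a power of $M(d,g)$. For each $\eps>0$, each sufficiently large $g$ and all $d$ large in terms of $g$, such a graph has at least $M+M^{1/3-\eps}$ vertices, where $M=M(d,g)$. For every $g$ outside the list above, the excess over the Moore bound is at least $\sqrt d$ for almost all integers $d$. We prove corresponding results for graphs of given maximum degree and diameter, which answer a question of Bermond and Bollob\'as from 1981. The proofs show that the eigenvalues of a nearly extremal graph form tight clusters of unequal sizes, and that algebraic integers cannot be distributed in this way.
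\end{abstract}

\section{Introduction}

The {\em girth} of a graph is the length of its shortest cycle. For real $d\ge 2$, let $n(d,g)$ be the least number of vertices in a graph with average degree at least $d$ and girth at least $g$. Determining this function is the Tur\'an problem for the family of all cycles shorter than $g$. The basic estimate is the {\em Moore bound} $n(d,g)\ge M(d,g)$, where
\[ M(d,2\ell+1)=1+d\sum_{i=0}^{\ell-1}(d-1)^i \quad\mbox{and}\quad M(d,2\ell+2)=2\sum_{i=0}^{\ell}(d-1)^i .\]
For regular graphs this follows from a breadth-first search, and in general it is a theorem of Alon, Hoory and Linial~\cite{AHL}. When $d\ge3$ is an integer, equality requires $g\in\{3,4,5,6,8,12\}$. This was proved by Feit and Higman~\cite{FH} for even $g$, and by Bannai and Ito~\cite{BI1} and Damerell~\cite{D} for odd $g$.

The graphs attaining the bound for $g=6,8,12$ are the incidence graphs of generalized polygons, and they underlie most of what is known about Tur\'an numbers of even cycles. Write $\mc{C}_{2\ell}=\{C_4,C_6,\dots,C_{2\ell}\}$. Keevash, Sudakov and Verstra\"ete~\cite{KSV} showed for $\ell\in\{2,3,5\}$ and infinitely many $n$ that these incidence graphs are extremal when one forbids $\mc{C}_{2\ell}$ and one long odd cycle. Along the way they proved that graphs close to the Moore bound are almost regular and pseudorandom. Their results are sharp for just three values of $\ell$ because the polygons do not exist for the others. This raises the question of how closely the Moore bound can be approached when it cannot be attained.

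Little is known about this, even for regular graphs. The difference between the order of a graph and the Moore bound is called its {\em excess}. For $d\ge3$, Bannai and Ito~\cite{BI2} ruled out excess one for odd $g\ge5$, and Biggs and Ito~\cite{BgI} ruled out excess two for even $g\ge 8$. A few further small values have been excluded for special parameters; see the survey~\cite{EJ}. Biggs~\cite{Bg} proved that the excess can be forced to be large for vertex-transitive graphs. Without a symmetry assumption, we know of no sequence of parameters for which the excess had been shown to tend to infinity. Amit, Hoory and Linial~\cite{AmHL} showed that the moment conditions on the eigenvalues give exactly the Moore bound, so some further input is needed.

\subsection{Main results}

Our first theorem improves the Moore bound by a power of itself.

\begin{thm}\label{main}
For every $\eps>0$ there is $g_0$ such that, if $g\ge g_0$ and $d$ is sufficiently large in terms of $g$ and $\eps$, then
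\[ n(d,g)\ \ge\ M(d,g)+M(d,g)^{1/3-\eps}.\]
\end{thm}

The second is a robust form of the theorems of Feit--Higman, Bannai--Ito and Damerell, with the same list of exceptions. Let $\varphi$ be Euler's function. For $\ell=4$ and $\ell\ge 6$ define
\begin{equation}\label{eq:kappa}
\eta_\ell=\frac12-\frac1{\varphi(\ell+1)}\quad\mbox{and}\quad \kappa_\ell=\frac{\eta_\ell\,\ell^2}{\ell+1+\eta_\ell\,\ell}.
\end{equation}
Since $1/4\le\eta_\ell<1/2$, we have $2/3\le\kappa_\ell<\ell/3$. Also $\kappa_\ell/\ell\to1/3$ as $\ell\to\infty$. We say that a statement holds for {\em almost all} integers $d$ if the exceptions have natural density zero.

\begin{thm}\label{allgirth}
Let $g\ge7$ and $g\notin\{8,12\}$.
\begin{itemize}
\item[(i)] $n(d,g)\ge M(d,g)+\sqrt d$ for almost all integers $d$. If $g=7$ this holds for all sufficiently large real $d$.
\item[(ii)] If $g=2\ell+2\ge14$ and $\kappa<\kappa_\ell$, then $n(d,g)\ge M(d,g)+d^{\kappa}$ for all sufficiently large real $d$.
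\end{itemize}
\end{thm}

Let $\mbox{z}(n,\mc{C}_{2\ell})$ be the largest number of edges in a $\mc{C}_{2\ell}$-free bipartite graph on $n$ vertices. The bound $\mbox{z}(n,\mc{C}_{2\ell})\le\frac12(r+1)n$, where $n=2(r^\ell+\dots+r+1)$, is \cite[Proposition 1.4]{KSV}. It is attained infinitely often for $\ell\in\{2,3,5\}$. For larger $\ell$ we obtain a polynomial saving for every large $n$.

\begin{thm}\label{zar}
Let $\ell\ge6$ and $0<\kappa<\kappa_\ell$. Let $n$ be sufficiently large, and define $r\in\mathbb R^+$ by $n=2(r^\ell+\dots+r+1)$. Then
\[ \mbox{z}(n,\mc{C}_{2\ell})\le\tfrac12(r+1)n-r^{1+\kappa}.\]
\end{thm}

These are improvements in a lower-order term. They do not decide the order of magnitude of $\mbox{z}(n,\mc{C}_{2\ell})$, or whether the Moore bound is asymptotically sharp.

\subsection{Diameter}

Let $N(d,\ell)$ be the largest order of a graph with maximum degree at most $d$ and diameter at most $\ell$. Here the Moore bound reads $N(d,\ell)\le M(d,2\ell+1)$, and the difference is called the {\em defect}. For $d\ge 3$ and $\ell\ge2$, defect one is impossible~\cite{EFH,BI2}, and there are partial results on other small defects; see~\cite{MS}. Bermond and Bollob\'as~\cite{BB} asked whether for every $c$ there are $d$ and $\ell$ with $N(d,\ell)\le M(d,2\ell+1)-c$. The vertex-transitive analogue was proved by Exoo, Jajcay, Ma\v{c}aj and \v{S}ir\'a\v{n}~\cite{EJMS}. Filipovski and Jajcay~\cite{FJ} showed that a negative answer would produce families of Ramanujan graphs. We answer the question positively for every diameter $\ell\ge3$.

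\begin{thm}\label{diam}
\begin{itemize}
\item[(i)] There is $c>0$ such that $N(d,3)\le M(d,7)-c\sqrt d$ for all large $d$.
\item[(ii)] For every $\ell\ge3$ we have $N(d,\ell)\le M(d,2\ell+1)-d^{1/4}$ for almost all $d$.
\item[(iii)] For every $\eps>0$, if $\ell$ is sufficiently large and $d$ is sufficiently large in terms of $\ell$ and $\eps$, then $N(d,\ell)\le M-M^{1/6-\eps}$, where $M=M(d,2\ell+1)$.
\end{itemize}
\end{thm}

\subsection{Organization}

Section~\ref{sec:three} proves the case of diameter three and outlines the general argument. Section~\ref{sec:walks} collects facts about walks, and Section~\ref{sec:degrees} shows that a graph with small excess is almost regular. In Section~\ref{sec:eigen} we locate the eigenvalues of such graphs. Section~\ref{sec:arith} contains the arithmetic part of the argument, and the theorems are deduced in Section~\ref{sec:proofs}. We close with some remarks and open problems.

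\subsection{Notation}

We write $d(v)$ for the degree of a vertex $v$, $A$ for the adjacency matrix, $D$ for the diagonal matrix of degrees, and $J$ for an all-ones matrix of the appropriate shape. Eigenvalues are counted with multiplicity, and $\|\cdot\|$ is the Euclidean norm. Unless stated otherwise, $\ell\ge3$ is fixed, $m=\ell+1$, and asymptotic notation refers to the degree tending to infinity. Implied constants may depend on all fixed parameters.

\section{Sketch of the method: diameter three}\label{sec:three}

We first prove Theorem~\ref{diam}(i), which is elementary. Suppose $G$ has maximum degree at most $d=q+1$, diameter at most three, and $n=M(d,7)-\delta$ vertices, where $\delta\le\sqrt q$.

\medskip
\nib{1. A matrix identity.} The graph is $d$-regular, since a breadth-first search from a vertex of smaller degree would give $\delta\ge q^2$. Let $F(x)=x^3+x^2-2qx-q$. The entries of $F(A)$ count non-returning walks of length at most three. Hence $F(A)-J$ is a non-negative symmetric matrix with row sums $\delta$, and every eigenvalue $\theta\ne d$ of $A$ satisfies $|F(\theta)|\le\delta$.

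\medskip
\nib{2. Clusters.} The roots of $F$ are $-\frac12+O(1/q)$ and $\pm\sqrt{2q}+O(1)$. Every eigenvalue $\theta\ne d$ is within $O(\delta/q)$ of one of them.

\medskip
\nib{3. Sizes of the clusters.} As $\mbox{Tr}(A^2)=nd$, the number of eigenvalues near $-\frac12$ is $(\frac12+O(q^{-1/2}))n$.

\medskip
\nib{4. Integrality.} The determinant of $2A+I$ is an odd integer. Therefore
\[ 1\le|\det(2A+I)|^{1/n}=O\Big(\Big(\frac{\delta+1}{q}\Big)^{1/2}q^{1/4}\Big),\]
and so $\delta=\Omega(\sqrt q)$. \qed

\medskip
In general there are $\ell$ clusters, whose sizes follow the semicircle law and so are unequal. In place of Step 4 we examine the irreducible factors of the characteristic polynomial. A factor of large degree must spread its roots almost evenly over the clusters, as otherwise its discriminant would be less than one. A factor of bounded degree must treat the clusters in a way that respects the Galois group of the $m$th cyclotomic field. Otherwise the sum of the squares of its roots would give too good a rational approximation to an algebraic number. Factors of these two kinds cannot add up to the semicircle weights.

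Matrix identities as in Step 1 are standard in this subject~\cite{BI2,BgI}. The use of discriminants to control the distribution of conjugates goes back to Schur~\cite{Sch} and Siegel~\cite{Si}. Related ideas appear in Serre's work on curves with many points~\cite{Se} and in the proof of the Bannai--Ito conjecture~\cite{BDKM}. Our use of the Subspace Theorem is modelled on the proof of Siegel's theorem by Corvaja and Zannier~\cite{CZ}.

\section{Counting walks}\label{sec:walks}

A walk is {\em non-returning} if no two consecutive steps use the same edge. Let $N_k$ be the matrix whose $(u,v)$ entry counts non-returning walks of length $k$ from $u$ to $v$, and let $W_k$ be the sum of its entries. We treat two cases together.
\begin{itemize}
\item In the {\em odd case}, $g=2\ell+1$ and $X=N_0+N_1+\dots+N_\ell$.
\item In the {\em even case}, $g=2\ell+2$ and $X=N_\ell+N_{\ell-2}+N_{\ell-4}+\cdots$.
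\end{itemize}

\subsection{Walks and polynomials}

Given a positive integer $q$, let $U_0=1$, $U_1=x$ and $U_{k+1}=xU_k-qU_{k-1}$. Put
\[ F=U_\ell+U_{\ell-1}\ \mbox{ in the odd case},\qquad F=U_\ell\ \mbox{ in the even case}.\]

\begin{lem}\label{rank}
If all but $b$ vertices of a graph have degree $q+1$, then $X-F(A)$ has rank $O(b)$. In particular, $X=F(A)$ if $b=0$.
\end{lem}

\nib{Proof.} We have $N_0=I$, $N_1=A$, $N_2=A^2-D$ and $N_{k+1}=AN_k-(D-I)N_{k-1}$ for $k\ge2$. With $D$ replaced by $(q+1)I$, this recurrence has the solution $U_k(A)-U_{k-2}(A)$, where we set $U_{-1}=U_{-2}=0$. The matrix $D-(q+1)I$ has rank at most $b$, so by induction $N_k-U_k(A)+U_{k-2}(A)$ has rank at most $2^kb$. Now sum over $k$. \qed

\medskip
We have $U_k(x)=q^{k/2}u_k(x/\sqrt q)$, where $u_k(2\cos\alpha)=\sin((k+1)\alpha)/\sin\alpha$. The polynomial $u_\ell$ has the $\ell$ simple roots $2\cos(\pi j/m)$, $1\le j\le \ell$. By the implicit function theorem, for large $q$ the roots of $F$ are
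\begin{equation}\label{eq:roots}
x_j=\sqrt q\,\xi_j(q^{-1/2}),\qquad 1\le j\le\ell .
\end{equation}
Here $\xi_j(t)$ is a convergent power series with real algebraic coefficients, independent of $q$, and $\xi_j(0)=2\cos(\pi j/m)$. In the even case $\xi_j$ is constant. Since $F$ is monic and its roots are $\Omega(\sqrt q)$ apart, every real $\theta$ satisfies
\begin{equation}\label{eq:near}
\min_j|\theta-x_j|=O\big(|F(\theta)|\,q^{-(\ell-1)/2}\big).
\end{equation}

\subsection{Walks and girth}

In the rest of this section $G$ has $n$ vertices, average degree $d$ and minimum degree at least two. Let
\[ \Lambda=\prod_v(d(v)-1)^{d(v)/nd}.\]
The function $x\log(x-1)$ is convex for $x\ge2$, so $\Lambda\ge d-1$. The following inequality is from~\cite{AHL}.

\begin{lem}\label{ahl}
$W_k\ge nd\Lambda^{k-1}$ for all $k\ge1$.
\end{lem}

\nib{Proof.} Take a random non-returning walk $\omega$ of length $k$, starting with a uniformly random directed edge. Each of its directed edges is then uniformly distributed. If $p(\omega)$ is the probability of $\omega$, then $W_k=\mathbb E[1/p(\omega)]\ge\exp\mathbb E[-\log p(\omega)]=nd\Lambda^{k-1}$. \qed

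\medskip
Let $Z$ be the vertex--edge incidence matrix of $G$, so that $ZZ^T=D+A$. Put $Y=X$ in the odd case and $Y=XZ$ in the even case.

\begin{lem}\label{columns}
If $G$ has girth at least $g$, then all entries of $Y$ are $0$ or $1$, and its average column sum is at least
\[ M(d,g)+(d-1)^\ell\Big(\frac{\Lambda}{d-1}-1\Big).\]
\end{lem}

\nib{Proof.} Two distinct non-returning walks of length at most $\ell$ with the same ends would give a cycle of length at most $2\ell$. So $X$ is a $0/1$ matrix. In the even case, if $uv$ is an edge and $X_{xu}=X_{xv}=1$, then there is a closed walk of odd length at most $2\ell+1$, which is impossible. So $XZ$ is also a $0/1$ matrix.

In the odd case the entries of $Y$ sum to $n+W_1+\dots+W_\ell$. By Lemma~\ref{ahl}, the average column sum is at least $1+d\sum_{i<\ell}\Lambda^i$. In the even case, the entries of $N_kZ$ sum to $W_k+W_{k+1}$ if $k\ge1$, and to $W_1$ if $k=0$. So the entries of $Y$ sum to $W_1+\dots+W_{\ell+1}$. There are $nd/2$ columns, so the average column sum is at least $2\sum_{i\le\ell}\Lambda^i$. In both cases, replace $\Lambda$ by $d-1$ everywhere except for one factor of the last term. \qed

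\section{Degrees in graphs of small excess}\label{sec:degrees}

In this section and in Proposition~\ref{girthcluster} we consider a sequence of graphs with the following properties, for some fixed $0<\kappa<\ell-2$:
\begin{equation}\label{eq:hyp}
\begin{array}{c}
\mbox{minimum degree at least $2$,\quad girth at least $g$,}\\
\mbox{average degree $d\to\infty$,\quad order $n\le M(d,g)+d^\kappa$.}
\end{array}
\end{equation}
Let $q+1$ be an integer nearest to $d$. Lemma~\ref{columns} gives $n\ge M(d,g)$, so $n=\Theta(q^\ell)$. Call a vertex {\em irregular} if its degree is not $q+1$.

\begin{lem}\label{degrees}
There are $o(n)$ irregular vertices, and they are incident with $o(nq)$ edges.
\end{lem}

\nib{Proof.} Let $f(x)=x\log(x-1)$ and $h(x)=f(x)-f(d)-f'(d)(x-d)$. Then $h$ is convex and non-negative for $x\ge 2$. For large $d$ we have $f''(x)=(x-2)/(x-1)^2\ge1/(2d)$ when $|x-d|\le\frac12$. Hence $h(d\pm\frac12)\ge1/(16d)$, and by convexity $h(x)\ge|x-d|/(8d)$ when $|x-d|\ge\frac12$.

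Let $S$ be the sum of $|d(v)-d|$ over the irregular vertices. Each term is at least $\frac12$, so
\[ \frac{\Lambda}{d-1}-1\ \ge\ \log\frac{\Lambda}{d-1}\ =\ \frac1{nd}\sum_vh(d(v))\ \ge\ \frac{S}{8nd^2}.\]
The column sums of $Y$ are at most $n$. So Lemma~\ref{columns} and (\ref{eq:hyp}) give $S=O(d^{\kappa+2})=o(n)$. There are at most $2S$ irregular vertices, and their degrees sum to at most $S+2Sd$. \qed

\section{Eigenvalues of nearly extremal graphs}\label{sec:eigen}

For $1\le j\le\ell$ put
\[ c_j=\cos\frac{2\pi j}{m}\qquad\mbox{and}\qquad w_j=\frac{1-c_j}{m}=\frac2m\sin^2\frac{\pi j}m .\]
We regard $c$ and $w$ as vectors in $\mathbb R^\ell$. Note that
\begin{equation}\label{eq:sums}
\sum_jc_j=-1,\qquad \|c\|^2=\frac m2-1,\qquad \sum_jw_j=1,\qquad w\cdot c=-\frac12,\qquad \|w\|^2=\frac3{2m}.
\end{equation}

Fix $0<\gamma<\ell$ and one of the two cases. Consider a sequence of graphs, each with an associated positive integer $q$, where $q\to\infty$ and the order $n$ is $O(q^\ell)$. The $j$th {\em cluster} of such a graph consists of its eigenvalues $\theta$ with $|\theta-x_j|\le q^{(1-\gamma)/2}$. An eigenvalue in no cluster is an {\em outlier}. We call the sequence {\em $\gamma$-clustered} if the $j$th cluster has size $(w_j+o(1))n$ for every $j$. This implies that there are $o(n)$ outliers.

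\subsection{The sizes of the clusters}

\begin{lem}\label{weights}
Suppose the graphs in the sequence have girth greater than $\ell+1$ and have $o(n)$ outliers. Suppose also that deleting $o(n)$ vertices leaves a graph $G'$ with maximum degree at most $q+1$ and average degree $(1+o(1))q$. Then the sequence is $\gamma$-clustered.
\end{lem}

\nib{Proof.} Pass to any subsequence along which the proportion of eigenvalues in the $j$th cluster tends to a limit $w_j'$, for each $j$. We must show that $w'=w$. Let $A'$ be the adjacency matrix of $G'$. By interlacing, the eigenvalue distribution of $A'/\sqrt q$ converges weakly to the measure $\nu$ with mass $w'_j$ at $2\cos(\pi j/m)$.

Attach infinite trees to $G'$ so as to make it $(q+1)$-regular without creating cycles. Only $o(nq)$ new edges meet $G'$. A closed walk of length $k\le\ell+1$ traces out a tree, so $k$ must be even. For $k=2i$, the number of such walks from a given vertex is $(\frac1{i+1}\binom{2i}{i}+o(1))q^i$, and each edge is used by $O(q^{i-1})$ of them in total. Thus $o(nq^i)$ of the walks starting in $G'$ leave $G'$. It follows that, for $k\le\ell+1$, the $k$th moment of the eigenvalue distribution of $A'/\sqrt q$ tends to the $k$th moment of the semicircle law on $[-2,2]$.

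One of $\ell$ and $\ell+1$ is even, and that moment is bounded. So the moments of order less than $\ell$ pass to the weak limit $\nu$. The $u_k$ are the orthogonal polynomials of the semicircle law, and hence
\[ \sum_j w_j'\,u_k(2\cos(\pi j/m))=\begin{cases}1&k=0,\\0&1\le k<\ell.\end{cases}\]
These $\ell$ equations determine $w'$. They are satisfied by $w$, by orthogonality of the vectors $(\sin(\pi jk/m))_j$ for $1\le k\le\ell$. \qed

\subsection{Small excess}

\begin{prop}\label{girthcluster}
A sequence of graphs satisfying (\ref{eq:hyp}) is $\gamma$-clustered for every $0<\gamma<\ell-\kappa$.
\end{prop}

\nib{Proof.} Choose $\lambda$ with $\kappa<\lambda<\ell-\gamma$. We claim that all but $o(n)$ eigenvalues satisfy $|F(\theta)|\le q^{\lambda/2}$. By (\ref{eq:near}), such eigenvalues are not outliers when $q$ is large. The proposition will then follow from Lemmas~\ref{degrees} and~\ref{weights}, on deleting the irregular vertices.

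Since $\mbox{Tr}(A^2)=nd$, only $O(n/q)$ eigenvalues have $|\theta|>q/2$. Let $V$ be the span of the eigenvectors with $|\theta|\le q/2$ and $|F(\theta)|>q^{\lambda/2}$. Let $V'$ consist of those $v\in V$ such that
\begin{itemize}
\item the coordinates of $v$ sum to zero,
\item $Xv=F(A)v$, and
\item $F(A)v$ vanishes at every irregular vertex.
\end{itemize}
By Lemmas~\ref{rank} and~\ref{degrees}, $V'$ has codimension $o(n)$ in $V$. So it suffices to show that $\dim V'=o(n)$.

Let $E=J-Y$. By Lemma~\ref{columns} this is a $0/1$ matrix with at most $d^\kappa$ ones per column on average. For a unit vector $v\in V'$ put $y=F(A)v$, so that $y\in V$ and $\|y\|^2\ge q^\lambda$. In the odd case $E^Tv=-y$. In the even case $E^Tv=-Z^Ty$, and
\[ \|Z^Ty\|^2=y^T(D+A)y\ge(q+1-q/2)\|y\|^2\ge q^{1+\lambda}/2 .\]
The sum of $\|E^Tv\|^2$ over an orthonormal basis of $V'$ is at most the number of ones in $E$. That number is at most $nd^\kappa$ in the odd case and at most $nd^{1+\kappa}/2$ in the even case. In both cases $\dim V'=O(nq^{\kappa-\lambda})=o(n)$. \qed

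\subsection{Small defect}

\begin{prop}\label{diamcluster}
Let $0<\kappa\le\ell/6$. Consider a sequence of graphs with maximum degree at most $d=q+1\to\infty$, diameter at most $\ell$, and $n=M(d,2\ell+1)-\delta$ vertices, where $\delta\le d^\kappa$. This sequence is $\gamma$-clustered, in the odd case, for every $0<\gamma<\ell-2\kappa$.
\end{prop}

\nib{Proof.} Suppose that for some vertex $v$ and some $1\le i\le\ell$ there are fewer than $dq^{i-1}$ vertices at distance $i$ from $v$. Then at most $dq^{\ell-1}-q^{\ell-i}$ vertices are at distance $\ell$ from $v$, so $\delta\ge q^{\ell-i}$. For large $q$ this is impossible when $i\le\lceil(\ell+1)/2\rceil$, because $\lfloor(\ell-1)/2\rfloor>\ell/6$. Hence the graph is $d$-regular and has girth greater than $\ell+1$.

By Lemma~\ref{rank} we have $F(A)=X$. The entries of $X$ are at least one and its row sums are $M(d,2\ell+1)$. So $F(A)-J$ is non-negative with row sums $\delta$, and all eigenvalues of $A$ but one satisfy $|F(\theta)|\le\delta$. By (\ref{eq:near}) there is at most one outlier, and Lemma~\ref{weights} applies. \qed

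\section{Clustered algebraic integers}\label{sec:arith}

We now show that $\gamma$ cannot be too close to $\ell$. The aim of this section is the following.

\begin{prop}\label{none}
\begin{itemize}
\item[(i)] In the even case with $\ell\ge6$, there is no $\gamma$-clustered sequence with $\gamma>\ell-\kappa_\ell$.
\item[(ii)] Let $0<\eps<1/3$ and let $\ell$ be sufficiently large in terms of $\eps$. In the odd case there is no $\gamma$-clustered sequence with $\gamma=(2/3+\eps)\ell$.
\item[(iii)] In the odd case with $\ell=3$, there is no $\gamma$-clustered sequence with $\gamma>2$.
\item[(iv)] Suppose that $\ell=4$, or $\ell\ge6$, or that $\ell=5$ and we are in the odd case. Let $\gamma=\ell-3/5$. There is a set $\mc{Z}\subset\mathbb N$ of density zero such that all but finitely many terms of any $\gamma$-clustered sequence have $q\in\mc{Z}$.
\end{itemize}
\end{prop}

\subsection{Factors of large degree}

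By a {\em factor} of a graph we mean a monic irreducible factor in $\mathbb Z[x]$ of its characteristic polynomial. The {\em pattern} of a factor is the vector $a=(a_1,\dots,a_\ell)$, where $a_j$ is the number of its roots in the $j$th cluster. The next lemma reduces the problem to factors of bounded degree.

\begin{lem}\label{average}
Let $\Phi\in\mathbb R^\ell$, let $\bar\Phi$ be the mean of its coordinates, and let $\Phi^\circ=\Phi-\bar\Phi\cdot(1,\dots,1)$. Suppose that
\begin{equation}\label{eq:test}
w\cdot\Phi<\min\Big\{0,\ \bar\Phi-\|\Phi^\circ\|\sqrt{1/\gamma-1/\ell}\Big\}.
\end{equation}
Then there is $K=K(\ell,\gamma,\Phi)$ with the following property. In any $\gamma$-clustered sequence, all but finitely many graphs have a factor of degree at most $K$, with no outliers among its roots, whose pattern satisfies $a\cdot\Phi<0$.
\end{lem}

\nib{Proof.} Choose $\rho$ strictly between the two sides of (\ref{eq:test}), so that $\rho<0$, and let $K$ be a large constant. List the factors with their multiplicities. Call a factor of degree $k$ {\em typical} if fewer than $k/K$ of its roots are outliers. There are $o(n)$ outliers, so the other factors have total degree $o(n)$. A typical factor of degree at most $K$ has no outliers.

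Let $P$ be a typical factor with degree $k>K$, roots $\theta_1,\dots,\theta_k$ and pattern $a$. Its discriminant is a non-zero integer, so
\[ \prod_{i\ne i'}|\theta_i-\theta_{i'}|\ge1 .\]
Two roots in the same cluster differ by at most $2q^{(1-\gamma)/2}$. Two roots in different clusters differ by $O(q^{1/2})$. At most $2k^2/K$ ordered pairs involve an outlier, and these differ by at most $2n=O(q^\ell)$. Taking logarithms to base $q$ and dividing by $k^2/2$ gives
\[ 0\le1-\frac{\gamma}{k^2}\sum_ja_j(a_j-1)+O(1/K)+o(1),\]
where the implied constant does not depend on $K$ or $P$. Therefore $\sum_j(a_j/k)^2\le1/\gamma+O(1/K)+o(1)$. Since $\sum_ja_j/k=1-O(1/K)$, we obtain
\[ \sum_j\Big(\frac{a_j}k-\frac1\ell\Big)^2\le\frac1\gamma-\frac1\ell+O(1/K)+o(1).\]
Now
\[ \frac{a\cdot\Phi}{k}=\bar\Phi\sum_j\frac{a_j}k+\sum_j\Big(\frac{a_j}k-\frac1\ell\Big)\Phi^\circ_j .\]
By the Cauchy--Schwarz inequality, $a\cdot\Phi\ge\rho k$ once $K$ and $q$ are large enough.

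Suppose that, for infinitely many graphs in the sequence, every typical factor of degree at most $K$ has $a\cdot\Phi\ge0$. For these graphs every typical factor of degree $k$ has $a\cdot\Phi\ge\rho k$. Summing over all factors gives $(w\cdot\Phi+o(1))n\ge\rho n-o(n)$, contrary to the choice of $\rho$. \qed

\subsection{Factors of bounded degree}

Consider a factor of degree at most $K$ with no outliers and with pattern $a$. The sum $s$ of the squares of its roots is an integer. By (\ref{eq:roots}),
\begin{equation}\label{eq:approx}
\frac sq=\sigma_a(q^{-1/2})+O(q^{-\gamma/2}),\qquad\mbox{where }\ \sigma_a(t)=\sum_ja_j\xi_j(t)^2 .
\end{equation}
The constant term of $\sigma_a$ is
\[ \beta_a=2\sum_ja_j+2\,a\cdot c .\]
There are finitely many possible patterns, so (\ref{eq:approx}) is a very good approximation to one of finitely many fixed power series. We use two classical theorems to exploit this.

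\medskip
\nib{Roth's Theorem} \cite{R}. {\em If $\beta$ is a real algebraic irrational and $\tau>2$, then $|\beta-s/q|=\Omega(q^{-\tau})$ for all integers $s$ and $q\ge1$.}

\medskip
\nib{The Subspace Theorem} (Schmidt \cite{S}). {\em Let $L_1,\dots,L_N$ be linearly independent linear forms in $N$ variables with algebraic coefficients, and let $\delta>0$. The non-zero $z\in\mathbb Z^N$ with $|L_1(z)\cdots L_N(z)|\le\|z\|^{-\delta}$ lie in finitely many proper subspaces of $\mathbb Q^N$.}

\medskip
In the even case $\sigma_a$ is constant and Roth's Theorem suffices. In the odd case we need the following lemma.

\begin{lem}\label{subspace}
Let $\sigma(t)$ be a convergent power series with real algebraic coefficients. Suppose there are pairs of integers $(q,s)$ with $q\to\infty$ and $s/q=\sigma(q^{-1/2})+O(q^{-15})$. Then $\sigma(0)$ has degree at most four over $\mathbb Q$.
\end{lem}

\nib{Proof.} Put $t=q^{-1/2}$. Let $z\in\mathbb Z^{30}$ be the vector of monomials $q^is^j$ with $i\ge0$, $0\le j\le4$ and $i+j\le7$. Then $\|z\|=O(q^7)$ and
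\[ q^is^j=q^7\big(f_{ij}(t)+O(t^{30})\big),\qquad\mbox{where }\ f_{ij}(t)=t^{2(7-i-j)}\sigma(t)^j .\]
Work over the field of real algebraic numbers. For $0\le k\le29$, the linear forms $L$ for which the power series $L((f_{ij}))$ is divisible by $t^k$ form a space of dimension at least $30-k$. So we can choose linearly independent forms $L_{29},L_{28},\dots,L_0$, in this order, with $L_k$ in the $k$th space. Then $|L_k(z)|=O(q^{7-k/2})$, and
\[ \prod_{k=0}^{29}|L_k(z)|=O(q^{-15/2}).\]
This is at most $\|z\|^{-1}$ for large $q$. By the Subspace Theorem, infinitely many of the pairs satisfy a single equation $Q(q,s)=0$, where $Q$ is a non-zero rational polynomial of degree at most four in $s$. Let $Q^*$ be the homogeneous part of $Q$ of highest degree. Since $s/q\to\sigma(0)$, dividing by $q^{\deg Q}$ gives $Q^*(1,\sigma(0))=0$. The polynomial $Q^*(1,y)$ is non-zero and has degree at most four. \qed

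\subsection{Proof of Proposition \ref{none}}

The group $\Gamma=(\mathbb Z/m\mathbb Z)^\times$ permutes the indices $j\in\{1,\dots,\ell\}$ by multiplication modulo $m$. It is also the Galois group of the $m$th cyclotomic field, and $h\in\Gamma$ sends $c_j$ to $c_{hj}$. Write $r_j=m/\gcd(j,m)$. Each divisor $r>1$ of $m$ occurs as $r_j$ for exactly $\varphi(r)$ values of $j$.

\medskip
\nib{A test vector.} Suppose $\ell=4$ or $\ell\ge6$. Let $\bar c_j$ be the average of $c_{hj}$ over $h\in\Gamma$. Then $\bar c_j=\mu(r_j)/\varphi(r_j)$, where $\mu$ is the M\"obius function. Put $\Phi=c-\bar c$. Averaging over $\Gamma$ is an orthogonal projection that fixes the constant vectors, so $\Phi$ is orthogonal to both $\bar c$ and $(1,\dots,1)$. Hence
\[ \|\Phi\|^2=\Big(\frac m2-1\Big)-\sum_{r\mid m,\ r>1}\frac{\mu(r)^2}{\varphi(r)}=\frac m2-\frac m{\varphi(m)}=m\eta_\ell\]
and $w\cdot\Phi=-\|\Phi\|^2/m$. So (\ref{eq:test}) holds if and only if $1/\gamma-1/\ell<\eta_\ell/m$. By (\ref{eq:kappa}), this is equivalent to $\gamma>\ell-\kappa_\ell$.

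If $a\cdot c$ is rational then it equals the average of its conjugates, which is $a\cdot\bar c$. Therefore
\begin{equation}\label{eq:irr}
a\cdot\Phi\ne0\quad\mbox{implies that $\beta_a$ is irrational.}
\end{equation}

\medskip
\nib{Proof of (i).} Apply Lemma~\ref{average} with this $\Phi$, and pass to a subsequence along which the pattern $a$ is constant. Then $\beta_a$ is irrational by (\ref{eq:irr}), and $|s/q-\beta_a|=O(q^{-\gamma/2})$ by (\ref{eq:approx}). Since $\gamma>\ell-\kappa_\ell>2\ell/3\ge4$, this contradicts Roth's Theorem.

\medskip
\nib{Proof of (ii).} Put $b_j=4\sqrt{r_j}/\varphi(r_j)$ and $\Psi=c+b$. In this paragraph only, asymptotics refer to $m\to\infty$. We have
\[ \|b\|^2=16\sum_{r\mid m,\ r>1}\frac r{\varphi(r)}=m^{o(1)}.\]
By (\ref{eq:sums}) it follows that $w\cdot\Psi=-\frac12+o(1)$, that $\bar\Psi=o(1)$, and that $\|\Psi^\circ\|=(1+o(1))\sqrt{m/2}$. Thus
\[ \|\Psi^\circ\|\sqrt{1/\gamma-1/\ell}\ \to\ \sqrt{\frac12\Big(\frac1{2/3+\eps}-1\Big)}\ <\ \frac12 .\]
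So we may assume that $\ell$ is large enough for $\Psi$ to satisfy (\ref{eq:test}), and also that $\gamma\ge30$.

By Lemma~\ref{average}, along a subsequence there are factors with a fixed pattern $a$ such that $a\cdot\Psi<0$. By (\ref{eq:approx}) and Lemma~\ref{subspace}, $a\cdot c$ has degree at most four. It is therefore fixed by a subgroup $H\le\Gamma$ of index at most four, and
\[ a\cdot c=\sum_ja_j\cdot\frac1{|H|}\sum_{h\in H}c_{hj}.\]
Fix $j$ and write $j/m=j'/r$, where $r=r_j$. The image $H'$ of $H$ in $(\mathbb Z/r\mathbb Z)^\times$ has at least $\varphi(r)/4$ elements. Its indicator function is an average of Dirichlet characters modulo $r$. Since $j'$ is coprime to $r$, the corresponding Gauss sums have absolute value at most $\sqrt r$. Hence $|\sum_{h\in H'}e^{2\pi ihj'/r}|\le\sqrt r$, and the average of $c_{hj}$ over $H$ is at least $-b_j$. This gives $a\cdot\Psi\ge0$, a contradiction.

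\medskip
\nib{Proof of (iii).} We argue as in Section~\ref{sec:three}. Here $x_2=-\frac12+O(1/q)$ and $w_2=\frac12$. The determinant of $2A+I$ is odd, and the outliers contribute a factor of at most $q^{o(n)}$ to its absolute value. So
\[ 0\le\frac1n\log_q|\det(2A+I)|\le\frac12\max\Big\{-1,\frac{1-\gamma}2\Big\}+\frac14+o(1).\]
This is false for $\gamma>2$.

\medskip
\nib{Proof of (iv).} We use two standard facts from \cite[Chapter 1]{KN}. A real sequence $f(q)$ is equidistributed modulo one if $f(q+1)-f(q)$ tends to an irrational limit. It is also equidistributed if $f(q)=\beta\sqrt q+\beta'+o(1)$ with $\beta\ne0$. In either case the set
\[ \mc{Z}(f)=\{q:\ f(q)\mbox{ is within $q^{-1/2}$ of an integer}\}\]
has density zero.

Suppose first that $\ell\ne5$. As $\kappa_\ell>3/5$, Lemma~\ref{average} applies to $\Phi=c-\bar c$. For a pattern $a$ with $a\cdot\Phi<0$ put $f_a(q)=q\,\sigma_a(q^{-1/2})$. Then $f_a(q+1)-f_a(q)\to\beta_a$, which is irrational by (\ref{eq:irr}). Since $\gamma>3$, (\ref{eq:approx}) shows that a factor with this pattern and no outliers can occur for large $q$ only if $q\in\mc{Z}(f_a)$. Let $\mc{Z}$ be the union of the sets $\mc{Z}(f_a)$ over the finitely many such patterns with $\sum_ja_j\le K$.

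Finally, consider the odd case with $\ell=5$. Here $w=(\frac1{12},\frac14,\frac13,\frac14,\frac1{12})$ and
\[ F(x)=x^5+x^4-q(4x^3+3x^2)+q^2(3x+1).\]
As $x_3=O(1)$, the equation $F(x_3)=0$ gives $x_3=-\frac13+\frac5{81q}+O(q^{-2})$. Direct substitution shows that $F(x)=(1-5x)/64$ whenever $x^2+\frac x2-\frac18=q$. By (\ref{eq:near}), the two roots of this quadratic are within $O(q^{-3/2})$ of $x_2$ and $x_4$. The five roots of $F$ sum to $-1$, so
\begin{equation}\label{eq:five}
x_2+x_4=-\tfrac12+O(q^{-3/2})\qquad\mbox{and}\qquad x_1+x_5=-\tfrac16-\tfrac5{81q}+O(q^{-3/2}).
\end{equation}

Take $\Phi=(\frac12,0,-1,0,\frac12)$. Then $\bar\Phi=0$, $w\cdot\Phi=-\frac14$ and $\|\Phi\|^2=\frac32$. For $\gamma=22/5$ we have $1/\gamma-1/5<1/24$, so (\ref{eq:test}) holds. Lemma~\ref{average} gives a factor of bounded degree, with no outliers, whose pattern satisfies $a\cdot\Phi<0$. The sum of its roots is an integer, so $f_a(q)=\sum_ja_jx_j$ is within $O(q^{-17/10})$ of an integer.

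If $a_1=a_5$ and $a_2=a_4$, then (\ref{eq:five}) gives
\[ f_a(q)=-\frac{a_1}6-\frac{a_2}2-\frac{a_3}3+\frac{5(a_3-a_1)}{81q}+O(q^{-3/2}).\]
For large $q$ this forces $a_3=a_1$, contrary to $a\cdot\Phi<0$. So $\beta=\sqrt3(a_1-a_5)+(a_2-a_4)$ is non-zero. By (\ref{eq:roots}) we have $f_a(q)=\beta\sqrt q+\beta'+o(1)$ for a constant $\beta'$, and $q\in\mc{Z}(f_a)$. Again we take $\mc{Z}$ to be a finite union of such sets. \qed

\section{Proofs of the theorems}\label{sec:proofs}

\nib{Proof of Theorems \ref{main} and \ref{allgirth}.} Write $g=2\ell+1$ or $g=2\ell+2$. Suppose that $0<\kappa<\ell-2$ and that $n(d,g)<M(d,g)+d^\kappa$ for a sequence of values $d\to\infty$. Take graphs witnessing this, and repeatedly delete vertices of degree at most one. This does not decrease the average degree, so the resulting graphs have average degree $d'\ge d$ and satisfy (\ref{eq:hyp}) with $d'$ in place of $d$. From $M(d',g)<M(d,g)+d^\kappa$ we get $d'=d+o(1)$. In particular, $q=d-1$ when $d$ is a large integer. By Proposition~\ref{girthcluster}, the sequence is $\gamma$-clustered for every $0<\gamma<\ell-\kappa$.

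For Theorem~\ref{allgirth}(ii), we may assume $\kappa>0$. Choose $\gamma$ with $\ell-\kappa_\ell<\gamma<\ell-\kappa$; this contradicts Proposition~\ref{none}(i).

For Theorem~\ref{allgirth}(i), take $\kappa=1/2$ and $\gamma=\ell-3/5$. If $g=7$ this contradicts Proposition~\ref{none}(iii). For the other values of $g$, Proposition~\ref{none}(iv) shows that all but finitely many exceptional integers $d$ satisfy $d-1\in\mc{Z}$.

For Theorem~\ref{main}, we may assume $\eps<1/3$. Take $\kappa=(1/3-\eps/2)\ell$ and $\gamma=(2/3+\eps/3)\ell$. If $\ell$ is large, this contradicts Proposition~\ref{none}(i) in the even case, as $\kappa_\ell/\ell\to1/3$, and Proposition~\ref{none}(ii) in the odd case. Since $M(d,g)=\Theta(d^\ell)$, we have $d^\kappa\ge M(d,g)^{1/3-\eps}$ for large $d$. \qed

\medskip
\nib{Proof of Theorem \ref{zar}.} A bipartite $\mc{C}_{2\ell}$-free graph with more edges than stated has girth at least $2\ell+2$ and average degree at least $d=r+1-2r^{1+\kappa}/n$. Since $n=M(r+1,2\ell+2)$, the mean value theorem gives $n-M(d,2\ell+2)=O(r^\kappa)$. For large $n$ this contradicts Theorem~\ref{allgirth}(ii), applied with an exponent between $\kappa$ and $\kappa_\ell$. \qed

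\medskip
\nib{Proof of Theorem \ref{diam}.} Part (i) was proved in Section~\ref{sec:three}, and it implies (ii) for $\ell=3$. For (ii) with $\ell\ge4$, apply Proposition~\ref{diamcluster} with $\kappa=1/4$ and $\gamma=\ell-3/5$, followed by Proposition~\ref{none}(iv). For (iii) we may assume $\eps<1/6$. Apply Proposition~\ref{diamcluster} with $\kappa=(1/6-\eps/2)\ell$ and $\gamma=(2/3+\eps/2)\ell$, followed by Proposition~\ref{none}(ii). \qed

\section{Concluding remarks}

\noindent $\bullet$ The exponent $1/3$ comes from the identity $\|w\|^2=3/(2m)$. As far as the discriminant is concerned, the eigenvalues behave as if there were only $2m/3$ clusters. A larger exponent seems to need information beyond the integrality of the spectrum. In particular, we do not know any $g$ for which $n(d,g)/M(d,g)$ is bounded away from one for large $d$.

\medskip
\noindent $\bullet$ The thresholds for $d$ in Theorems~\ref{main}, \ref{allgirth}(ii), \ref{zar} and~\ref{diam}(iii) are ineffective, since they rest on the theorems of Roth and Schmidt. We expect the exceptional sets in Theorems~\ref{allgirth}(i) and~\ref{diam}(ii) to be finite. The most interesting remaining case is $g=10$, where (\ref{eq:approx}) is slightly too weak to contradict Roth's Theorem.

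\medskip
\noindent $\bullet$ The method says nothing about girth five or diameter two, where there are two clusters of asymptotically equal size. It remains open whether the excess and defect are unbounded there.

\medskip
\noindent $\bullet$ We have kept the girth fixed and let the degree grow. It is natural to ask whether the excess is at least $M(d,g)^{c}$, for some $c>0$, when $d\ge3$ is fixed and $g\to\infty$. The obstacle to adapting our argument is to control factors whose degree tends to infinity but is at most a constant times $\ell$.

\end{document}
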